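# Sensitivity and adjoint calculus for arbitrary small-BV solutions of genuinely nonlinear systems of conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** The existing sensitivity calculus for general hyperbolic systems assumes that the solution is piecewise regular with finitely many shocks. We remove this assumption for genuinely nonlinear $n\times n$ systems with small total variation, on arbitrary time intervals. We first show that the entropy semigroup is Lipschitz continuous in the sup norm of primitives. We then show that, along every Lipschitz family of shift differentiable data, the solution is shift differentiable for almost every parameter value, including at every shock and interaction point. The derivative is the unique solution of a linearized problem. We also give a criterion for differentiability at a prescribed datum, and a minimum principle with a BV adjoint state at every local minimizer.

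## 1. Introduction and results

Consider
$$u_t+f(u)_x=0,\qquad u(0,\cdot)=u_0,\qquad u\in\mathbb R^n .$$
The flux is smooth near $0$, and $A=Df$ has distinct real eigenvalues $\lambda_i$ with eigenvectors normalized by $l_i\cdot r_j=\delta_{ij}$. All fields are genuinely nonlinear: $\nabla\lambda_i\cdot r_i>0$. Examples are isentropic and isothermal gas dynamics and the shallow water equations. We normalize $f(0)=0$ and $|\lambda_i|<1$.

A *solution* is the semigroup entropy solution [4] with $\|u_0\|_\infty+\mathrm{TV}u_0<\delta$. The small number $\delta$ and all constants $C$ depend only on $f$. A *potential* of $u$ is a Lipschitz map $U$ with $U_x=u$ and $U_t=-f(u)$. A *continuity point* is a point where $u$ has an essential limit.

### Previous results

For scalar laws, a sensitivity and adjoint calculus for general entropy solutions was developed by Bressan–Guerra [6], Bouchut–James [2] and Ulbrich [16]. For systems the semigroup is Lipschitz in $L^1$ [8], but much less is known about derivatives.

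- Bressan–Marson [9, 10] and Bressan–Shen [11] obtained a variational calculus and maximum principles. They assume that the solution is piecewise regular with finitely many shocks.
- Breitkopf–Ulbrich [3] proved continuous Fréchet differentiability for the generalized Riemann problem, for short times, without rarefactions, shock interactions or shock formation. Their paper is our starting point.
- Bianchini [1] studied shift differentials of vector-valued BV functions, and more is known for the special class of Temple systems (see [14, §4]).
- Around a general BV solution, the linearized system has measure solutions (Crasta–LeFloch [12], LeFloch [14]). These are not unique, even around a single rarefaction [14].

To my knowledge, Theorems A, B and D and Corollary C below are new for general genuinely nonlinear systems, already for $n=2$.

### Stability in a weak norm

**Theorem A.** *Any two potentials satisfy*
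$$|U(t,x)-V(t,x)|\le C\sup_{|y-x|\le t}|U(0,y)-V(0,y)|.$$

### Differentiability

A *motion* is a vector $a=(c,\zeta)\in\mathbb R^n\times\mathbb R^2$, with $\zeta=(\tau,\xi)$. It generates the symmetry $U\mapsto U(\cdot+h\zeta)+hc$. For a state $\omega$ and a point $P=(t_P,x_P)$, put
$$a\langle\omega\rangle=c-\tau f(\omega)+\xi\omega,\qquad |a|_P=\operatorname*{ess\,lim\,sup}_{Q\to P}|a\langle u(Q)\rangle|,\qquad N_P=\{a:|a|_P=0\}.$$
On $t=0$ we allow only motions with $\tau=0$.

Let $U^h$ be potentials with $\|U^h(0,\cdot)-U(0,\cdot)\|_\infty=O(h)$. Define the *defect*
$$d(P,a)=\limsup_{h\to0,\ Q\to P}\frac{|U^h(Q)-U(Q+h\zeta)-hc|}{|h|}.$$
The family is *shift differentiable at $P$* if $d(P,a_P)=0$ for some motion $a_P$. At a continuity point this gives $\partial_hU^h(P)|_{h=0}=w(P)$, where $w(P)=a_P\langle u(P)\rangle$. At a shock of speed $\lambda$ it also gives the shock displacement $h(\lambda\tau-\xi)$. At an interaction point it says that the whole wave pattern is translated. Unlike [6, 16], we measure the remainder on potentials.

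The *data* are shift differentiable if the same condition holds at every point of $t=0$, with $Q$ restricted to that line. Examples are $u_0+hv$ with $v\in L^1\cap BV$, and piecewise $C^1$ data with moving jumps as in [3].

An *$i$-characteristic* is a Lipschitz curve $\gamma$ for which there is a BV function $\omega$ with
$$u(s,\gamma(s)\pm)=\omega(s),\qquad \dot\gamma(s)=\lambda_i(\omega(s))\qquad\text{for a.e. }s .$$
Along it we define linear forms on motions by
$$\Lambda(s)\cdot a=l_i(\omega(s))\cdot a\langle\omega(s)\rangle .$$
They satisfy $|\Lambda(s\pm)\cdot a|\le C|a|_{(s,\gamma(s))}$. Let $\Lambda_\gamma$ be the limit of $\Lambda$ at the final point of $\gamma$. Let $\Gamma(P)$ be the set of characteristics, of all families, that run from time $0$ to $P$.

Fix $T>0$. A set $G\subset[0,T]\times\mathbb R$ is *thick* if its complement consists of continuity points with $t>0$ and meets each characteristic and each horizontal line in a countable set. A *linearized solution* is a Borel field of motions $(a_P)$ on a thick set $G$, with $\sup|a_P|_P<\infty$, such that
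$$\Lambda_\gamma\cdot a_P=\Lambda(0+)\cdot a_{(0,\gamma(0))}+\int_{(0,t_P)}a_{(s,\gamma(s))}\cdot d\Lambda(s)\qquad(P\in G,\ t_P>0,\ \gamma\in\Gamma(P)).\tag{1}$$
The integral converges by Lemma 8. Where everything is smooth, (1) says $w_t+A(u)w_x=0$, so $w_x$ solves the usual linearized system.

A point $P$ is *simple* if $\#\Gamma(P)=n+2-\dim N_P$. We shall see that this is the smallest possible number. It equals $n$ at a continuity point, $n+1$ on a shock, and $n+2$ where two shocks collide.

**Theorem B.**

(a) *Two linearized solutions with the same initial motions agree, modulo $N_P$, wherever both are defined.*

(b) *Suppose that the data are shift differentiable and that all points with $0<t\le T$ are simple. Then the family is shift differentiable everywhere on $[0,T]\times\mathbb R$, and $(a_P)$ is a linearized solution.*

(c) *Let $\theta\mapsto U^\theta(0,\cdot)$ be any family on an interval that is Lipschitz for the sup norm. For almost every $\theta$ the following holds for the family $h\mapsto U^{\theta+h}$. If its data are shift differentiable, then it is shift differentiable on a thick set, and $(a_P)$ is a linearized solution. This set contains the line $t=T$, on which one can take $\tau=0$.*

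Part (c) assumes nothing about the wave structure. In (b) and (c), dominated convergence gives $(u^h(t)-u(t))/h\to w_x(t)$ in distributions for every $t\le T$.

### Cost functionals and the adjoint

Let $\Phi\in C^2$ vanish for $|x|\ge L$, and put
$$J(u_0)=\int\Phi(x,u(T,x))\,dx,\qquad g(x)=\Phi_u(x,u(T,x)).$$
For a field of motions $a(x)$ with $\tau=0$, set $w=a\langle u(T,\cdot)\rangle$ and
$$\mathcal J(a)=-\int w\cdot D^cg+\sum_x\big(\xi\,[\Phi]-[g\cdot w]\big).$$
Here $D^c$ is the non-atomic part of the derivative, $[\cdot]$ is the right value minus the left value, and $w^\pm=a(x)\langle u(T,x\pm)\rangle$. If $w\in BV$, this is the familiar expression $\int g\cdot D^cw+\sum\xi[\Phi]$.

**Corollary C.** *At the parameter values covered by Theorem B(c), $dJ/d\theta=\mathcal J(a_{(T,\cdot)})$.*

*In Theorem B(b), suppose also that $\#\Gamma(P)\le n+1$ on $t=T$. Then the same formula holds, and $v\mapsto J(u_0+v)$ is Fréchet differentiable at $0$ in $L^1\cap BV$.*

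Exceptional parameter values do occur. For Burgers' equation, $J$ generally has a kink when two shocks merge exactly at time $T$.

An *adjoint state* is a compactly supported $p\in L^\infty(0,T;BV)\cap C([0,T];L^1)$ such that the measure $p_x$ vanishes on the discontinuity set of $u$ and
$$\iint\big(a_t\langle u\rangle+A(u)\,a_x\langle u\rangle\big)\cdot p_x=\int p(0,x)\cdot c_x(0,x)\,dx-\mathcal J(a(T,\cdot)).\tag{2}$$
This is required for all smooth fields $a(t,x)$ with $\zeta=0$ near $t=0$ and $\tau=0$ near $t=T$.

Testing with $c$ gives $p_t+A(u)^{\top}p_x=0$ and $p(T)=g$. In the piecewise smooth case, testing with $\xi$ gives the known conditions on shocks: $[u]\cdot\dot p=0$ along a shock, and $[u]\cdot p=[\Phi]$ at its endpoint on $t=T$.

**Theorem D.** *Let $u$ be any solution. Let $K\subset L^1\cap BV$ be nonempty and convex, and let $R:K\to\mathbb R$ be convex. Suppose that*
$$\limsup_{h\downarrow0}\frac{J(u_0+hv)-J(u_0)}h+R(v)\ge0\qquad(v\in K).$$
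*Then there is an adjoint state with*
$$\int p(0,x)\cdot v(x)\,dx+R(v)\ge0\qquad(v\in K).$$

The hypothesis holds at every local minimizer of $J+R_0$ on $u_0+K$, where $0\in K$ and $R_0$ is convex: take $R(v)=R_0(u_0+v)-R_0(u_0)$. Taking instead $K=L^1\cap BV$ and $R=-J'(u_0)$ shows that the gradient of $J$, whenever it exists, is the initial value of an adjoint state.

**Scope.** We do not treat linearly degenerate fields or source terms, which [3] allows in its setting. We do not claim that the adjoint state is unique.

**Method.** We compare potentials along backward characteristics, as in the scalar Lax–Oleinik theory and in Dafermos' work [13]. The coupling between families produces a quadratic error, which a BV estimate for fluxes along curves lets us integrate by parts. The reference domain of [3] is replaced by a frame that moves along a single characteristic.

## 2. Preliminaries

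We use three known facts.

**(F1) Front tracking** [4, Ch. 7–8]. Solutions satisfy $\mathrm{TV}u(t)\le C\,\mathrm{TV}u_0$, have propagation speed at most $1$, and are limits of front tracking approximations $u^\nu$. We may therefore restart a solution at any time and extend its datum by constants outside an interval. After reducing $\delta$, all our estimates apply to these truncated solutions.

In $u^\nu$ the fronts $x_\alpha$ have strengths $\sigma_\alpha$ and jumps $j_\alpha$. Shocks have Rankine–Hugoniot speed. Rarefaction fronts have strength $O(\nu)$ and the characteristic speed of their right state. Non-physical fronts, counted as an extra family, have speed $1$ and total strength $O(\nu)$. The speed perturbations that make all interactions binary are chosen with sum at most $\nu$.

At an interaction of $\sigma'$ and $\sigma''$, each of the sums
$$\sum|\sigma_\alpha|,\qquad\sum|\sigma_\alpha|\dot x_\alpha,\qquad\sum j_\alpha\dot x_\alpha\tag{3}$$
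over one family changes by $O(|\sigma'\sigma''|)$. There is an additional change $O(\min(|\sigma'|,|\sigma''|))$ if the two fronts have the same family and opposite signs. By the Glimm estimates, all these changes add up in absolute value to at most $C\,\mathrm{TV}u_0+o(1)$.

If $u^\nu_-$ is the leftmost state, then
$$U^\nu=\text{const}+xu^\nu_--tf(u^\nu_-)+\sum j_\alpha\,(x-x_\alpha(t))_+$$
satisfies $U^\nu_x=u^\nu$ and $U^\nu_t=-f(u^\nu)+O(\nu)$. For suitable constants, $U^\nu\to U$ locally uniformly.

**(F2) Decay of positive waves** ([5]; [4, Ch. 10]). Let $\eta=\mathrm{TV}u(s)$. The $i$-wave measure $\mu^i$ of $u(t)$, $t>s$, satisfies
$$(\mu^i)^+(I)\le C\big(|I|/(t-s)+\eta^2\big).$$
If $\bar u$ is a value of $u(t)$, then $u_x(t)-\sum_i r_i(\bar u)\mu^i$ has mass at most $C\eta^2$. Since $|\mu^i|=2(\mu^i)^+-\mu^i$, it follows that
$$\mathrm{TV}(u(t);(x_1,x_2))\le C\Big(|u(t,x_2-)-u(t,x_1+)|+\frac{x_2-x_1}{t-s}+\eta^2\Big).\tag{4}$$

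**(F3) Structure** ([7]; [4, Ch. 10]). Apart from a countable set, the discontinuity points with $t>0$ lie on countably many Lipschitz curves. At each such point $u$ has limits $u^\pm$ from the two sides of the curve, and they form a Lax shock.

Along any Lipschitz curve $\beta$,
$$\tfrac d{dt}U(t,\beta(t))=\dot\beta\,u^\pm-f(u^\pm)\quad\text{a.e.},\qquad u^\pm=u(t,\beta(t)\pm).\tag{5}$$
To see this, apply the chain rule on almost every translate $\beta+\varepsilon$ and let $\varepsilon\to0\pm$.

**Lemma 1.** *If $|\dot\beta|\le2$ and $\dot\beta\in BV$, then $y=\frac d{dt}U(t,\beta(t))$ satisfies*
$$\mathrm{TV}y\le C(\mathrm{TV}u_0+\delta\,\mathrm{TV}\dot\beta).$$

*Proof.* By lower semicontinuity it suffices to treat $U^\nu$ and a polygon $\beta$ in general position. Then
$$y=\dot\beta\,u^\nu(t,\beta)-f(u^\nu_-)-\sum_{x_\alpha<\beta}j_\alpha\dot x_\alpha .$$
The jumps of $y$ at vertices of $\beta$ total at most $C\delta\,\mathrm{TV}\dot\beta$. Those at interactions are controlled by (3). When a front crosses $\beta$, the jump of $y$ is at most $C|\sigma_\alpha||\dot x_\alpha-\dot\beta|$.

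At such a crossing, in either direction, the functional
$$\Psi=\sum_{x_\alpha<\beta}|\sigma_\alpha|(\dot x_\alpha-\dot\beta)$$
decreases by $|\sigma_\alpha||\dot x_\alpha-\dot\beta|$. Moreover $|\Psi|\le C\,\mathrm{TV}u_0$, and its other jumps total at most $C\,\mathrm{TV}u_0\,(1+\mathrm{TV}\dot\beta)+o(1)$. This bounds the contribution of the crossings. ∎

**Lemma 2.** *There is $\kappa>0$ such that, for small states $\omega,v$ and $Y=\lambda_i(\omega)(v-\omega)-f(v)+f(\omega)$,*
$$l_i(\omega)\cdot Y\le C|Y|^2-\kappa|v-\omega|^2 .$$

*Proof.* Write $q=v-\omega=q_ir_i(\omega)+q^\perp$ with $l_i(\omega)\cdot q^\perp=0$. Since $Y=(\lambda_i-A)q^\perp+O(|q|^2)$, we have $|q^\perp|\le C(|Y|+|q|^2)$. Also $l_i\cdot D^2f(r_i,r_i)=\nabla\lambda_i\cdot r_i>0$, so
$$l_i\cdot Y=-\tfrac12\,l_i\cdot D^2f(q,q)+O(|q|^3)\le-2\kappa|q|^2+C|q^\perp|^2 .$$
Combine the two estimates. ∎

## 3. The moving-frame inequality and Theorem A

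A *path* is a Lipschitz map $s\mapsto a(s)=(c(s),\zeta(s))$ with $\dot a\in BV$. If its interval starts at time $0$, we require $\tau=0$ near $0$.

**Lemma 3.** *Let $(\gamma,\omega)$ be an $i$-characteristic of $u$ on $[t_0,t_1]$, let $V$ be a potential of a solution $v$, and let $a$ be a path. Put*
$$Z(s)=V\big((s,\gamma(s))-h\zeta(s)\big)-hc(s)-U(s,\gamma(s)).$$
*For small $h$,*
$$l_i(0)\cdot Z(t_1)+h\int_{t_0}^{t_1}\Lambda\cdot\dot a\,ds\le C|Z(t_0)|+C\delta|Z(t_1)|+C\int_{(t_0,t_1)}|Z|\,d\rho+O(h^2),\tag{6}$$
*where $\rho=|d\omega|+|d\dot Z|$ has mass at most $C(\mathrm{TV}\omega+\mathrm{TV}v_0)+O(h)$. The $O$-terms and the smallness of $h$ depend only on $f$, $\delta$ and the path.*

*Proof.* The shifted curve is a graph with slope $(\dot\gamma-h\dot\xi)/(1-h\dot\tau)$. This slope has variation at most $C\,\mathrm{TV}\omega+O(h)$. Lemma 1 and (5) give the bound on $\rho$, and also $|\dot Z|\le C\delta$.

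Write $v$ for the right trace of $v$ on the shifted curve. By (5), $\dot Z=Y-h\dot a\langle v\rangle$, with $Y$ as in Lemma 2. Hence
$$l_i(\omega)\cdot\dot Z+h\Lambda\cdot\dot a\le C|Y|^2-\kappa|v-\omega|^2+C|h||\dot a||v-\omega|\le C|\dot Z|^2+O(h^2).$$
Integrate this, using
$$\int l_i(\omega)\cdot\dot Z=l_i(\omega)\cdot Z\Big|_{t_0}^{t_1}-\int Z\cdot dl_i(\omega),\qquad\int|\dot Z|^2=Z\cdot\dot Z\Big|_{t_0}^{t_1}-\int Z\cdot d\dot Z .$$
Since $|l_i(\omega)-l_i(0)|\le C\delta$, we obtain (6). ∎

**Lemma 4.**

(a) *Every characteristic satisfies $\mathrm{TV}\omega\le C\,\mathrm{TV}u_0$.*

(b) *Let $U_k\to U$ uniformly, and let $\gamma_k$ be characteristics of $u_k$ from time $t_0$ to points $Q_k\to P$. Along a subsequence, $\gamma_k\to\gamma$ uniformly and $\omega_k\to\omega$ in $L^1$, where $(\gamma,\omega)$ is a characteristic of $u$ ending at $P$.*

(c) *If $t_P>0$, then $\Gamma(P)$ contains a characteristic of each family.*

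*Proof.* (a) Apply (6) with $V=U$ and $a=(0,0,\xi(s))$, where $\xi\in C_c^\infty(t_0,t_1)$ and $|\xi|\le1$. Then $|Z|\le C\delta|h|$. Divide by $h$, let $h\downarrow0$, and take the supremum over $\xi$. This gives
$$\mathrm{TV}\big(l_i(\omega)\cdot\omega\big)\le C\delta(\mathrm{TV}\omega+\mathrm{TV}u_0).$$
Lemma 1 gives
$$\mathrm{TV}\big(\lambda_i(\omega)\omega-f(\omega)\big)\le C(\mathrm{TV}u_0+\delta\,\mathrm{TV}\omega).$$
The map $\omega\mapsto(l_i(\omega)\cdot\omega,\ \lambda_i(\omega)\omega-f(\omega))$ has the injective differential $(l_i(0),\ \lambda_i(0)-A(0))$ at $0$, so it is bi-Lipschitz near $0$. Thus $\mathrm{TV}\omega\le C\,\mathrm{TV}u_0+C\delta\,\mathrm{TV}\omega$, and the last term can be absorbed.

(b) Use (a) and the theorems of Helly and Ascoli. The identities $\dot\gamma=\lambda_i(\omega)$ and $\frac d{ds}U(s,\gamma)=\dot\gamma\omega-f(\omega)$ pass to the limit. By (5), we then have $Y=0$ in Lemma 2 for $v=u^\pm$. Hence $u^\pm=\omega$ a.e.

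(c) Solve $\dot\gamma=\lambda_i(u^\nu)+\sqrt\nu$ backward from a point near $P$. On the left of any $i$-front, this speed strictly exceeds the speed of the front. So the backward curve can meet an $i$-front only from the right, and then it crosses it. Fronts of each other family are also crossed transversally, in one direction only. Distinct backward curves therefore never merge, and a generic starting point avoids all interaction points.

For each family, all crossings change the total strength on the left of $\gamma$ in the same direction. By (3), the total strength crossed is at most $C\,\mathrm{TV}u_0+o(1)$. Now let $\nu\to0$ as in (b). ∎

**Proof of Theorem A.** Let $m$ be the maximum of $|V-U|$ on the backward triangle with vertex $(t,x)$, and let $m_0$ be its maximum on the base. For $P$ in the triangle, Lemmas 3 and 4 with $a=0$ give
$$l_i(0)\cdot(V-U)(P)\le Cm_0+C\delta m\qquad(1\le i\le n).$$
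Exchanging $U$ and $V$ gives the opposite bounds. Hence $m\le Cm_0+C\delta m$, and so $m\le Cm_0$. ∎

We also need $\rho$ to be small near continuity points. Fix $u$. An open triangle $\{t_*<t<t_*+r-|x-x_*|\}$ is *$\eta$-quiet* if $v(t_*)$ has variation at most $\eta$ on its base whenever $\|V-U\|_\infty$ is small enough.

Suppose that both potentials in Lemma 3 are close to this fixed $U$, and that over a time interval $I$ the curve and its shift lie in an $\eta$-quiet triangle. Applying Lemmas 3 and 4(a) to the truncated solutions gives
$$\rho(I)\le C\eta+O(h).\tag{7}$$

**Lemma 5.** *Every continuity point $P$ with $t_P>0$ lies in an $\eta$-quiet triangle, for every $\eta>0$.*

*Proof.* Put
$$m(r,k)=\limsup_{V\to U}\mathrm{TV}\big(v(t_P-r);[x_P-kr,x_P+kr]\big),\qquad m=\sup_k\limsup_{r\to0}m(r,k),$$
where $V=U$ is allowed. Then $m\le C\delta$.

By Helly's theorem, $V\to U$ implies $v(t)\to u(t)$ in $L^1_{\rm loc}$ for each $t$. So at time $t_P-r$ we can enlarge the interval by at most $r$ on each side, in such a way that the values of $v$ at its ends are $u(P)+o(1)$ as $r\to0$. For $N\ge k+2$, apply (4) to the solution truncated at time $t_P-Nr$. This gives
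$$m(r,k)\le C\Big(o(1)+\frac{k+1}{N-1}+m(Nr,2)^2\Big).$$
Let $r\to0$ and then $N\to\infty$. We get $m\le Cm^2$, so $m=0$. ∎

## 4. Propagation of defects

In this section $h$ ranges over any set of nonzero numbers accumulating at $0$, and the data are shift differentiable. By Theorem A, $|U^h-U|\le M|h|$ for some $M\ge1$.

The difference of the translates of $U$ by $ha$ and $hb$, divided by $h$, is an average of $(a-b)\langle u\rangle$ over short segments. It converges to that function in $L^1_{\rm loc}$. Hence
$$|d(P,a)-d(P,b)|\le|a-b|_P\le d(P,a)+d(P,b).\tag{8}$$
So $d(P):=\min_ad(P,a)$ exists and is at most $M$. Both $d(P,a)$ and $|a|_P$ are upper semicontinuous in $P$. Theorem A, applied to $U^h$ and a translate of $U$, shows that the initial motions have defect $0$.

A *test sequence* $(U_k,V_k,h_k)$ is either $(U,U^h,h)$ or $(U^h,U,-h)$, along a sequence $h\to0$. Put
$$Z_k(Q,a)=V_k(Q-h_k\zeta)-h_kc-U_k(Q).$$
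For both types,
$$\limsup_k|Z_k(Q_k,a_k)|/|h_k|\le d(P,a)\qquad\text{if }Q_k\to P,\ a_k\to a.\tag{9}$$

Let $\gamma$ be an $i$-characteristic of $u$ on $[t_0,t_1]$, ending at $P$. A number $F$ is a *prediction along $\gamma$ with error $\varepsilon$* if
$$l_i(0)\cdot Z_k(Q_k,a)\le h_k(F-\Lambda_\gamma\cdot a)+|h_k|\big(\varepsilon+C_0\delta\,d(P,a)+o(1)\big).\tag{10}$$
This is required for every motion $a$, every test sequence, and all characteristics $\gamma_k\to\gamma$ of $u_k$ that run from time $t_0$ to points $Q_k\to P$. The constant $C_0$ depends only on $f$ and is fixed by the next proof.

**Lemma 6.**

(a) *Let $b$ be a path and $e(s)=d((s,\gamma(s)),b(s))$. Suppose that $e\le M'$ everywhere, and that $e\le m$ outside finitely many open intervals $I_j\Subset(t_0,t_1)$. Suppose that over $\bar I_j$ the curve lies in an $\eta_j$-quiet triangle. Then*
$$F=\Lambda_\gamma\cdot b(t_1)-\int\Lambda\cdot\dot b\,ds=\Lambda(t_0+)\cdot b(t_0)+\int_{(t_0,t_1)}b\cdot d\Lambda\tag{11}$$
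*is a prediction with error $C(e(t_0)+\delta m+M'\sum\eta_j)$.*

(b) *Suppose that $\gamma$ starts at $Q$ and lies in an $\eta$-quiet triangle, with $\eta\le\delta$. For any motion $b$, the number $\Lambda(t_0+)\cdot b$ is a prediction with error $C(d(Q,b)+M\eta)$.*

(c) *Suppose that $t_0=0$, that $d(P)\le m$, and that $d\le m$ on $\gamma$ except at countably many continuity points. For each $\eta\in(0,1)$ there is a prediction with error $C(\delta m+M\eta)$.*

*Proof.* (a) Apply Lemma 3 to $\gamma_k$ and the path $b+\chi\,(a-b(t_1))$, extended as a constant after $t_1$. Here $\chi$ increases smoothly from $0$ to $1$ in a short interval just before $t_1$. By (8) and upper semicontinuity, the defect of this path on that interval is at most $2m+d(P,a)+o(1)$ as the interval shrinks.

Bound $|Z|/|h_k|$ in (6) by (9), which is uniform on compact sets of times. The measure $\rho$ has total mass at most $C\delta$, and (7) applies on each $I_j$. By Lemma 4(b), $\Lambda_k\to\Lambda$ in $L^1$. Let $k\to\infty$ and then shrink the interval. Since $\int\dot\chi\,\Lambda\to\Lambda_\gamma$, we obtain (10).

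(b) Argue in the same way with a path that moves from $b$ to $0$ just after $t_0$, and from $0$ to $a$ just before $t_1$. By (8), its defect is at most $2M+d(Q,b)+d(P,a)+o(1)$. Now (7) applies on the whole interval.

(c) Each $s\in[0,t_1]$ has a relatively open interval $I_s$ and a motion $b_s$ whose defect along $\gamma$ over $I_s$ is less than $d((s,\gamma(s)))+\eta$. Take $b_0$ to be the initial motion, and let $\bar I_s$ contain no endpoint of $[0,t_1]$ other than $s$. At the $j$-th exceptional time, use Lemma 5 to choose $I_s$ so that the curve over $\bar I_s$ lies in a $2^{-j}\eta$-quiet triangle.

Take a finite subcover and join the $b_s$ by a smooth partition of unity. By (8), a convex combination of motions with defect at most $r$ has defect at most $3r$. So the resulting path $b$ has $e\le3(m+\eta)$ outside the exceptional intervals, $e\le6M$ everywhere, and $e(0)=0$. Apply (a). ∎

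**Lemma 7.** *Suppose that every characteristic $\gamma$ from time $t_0$ to $P$ has a prediction $F(\gamma)$ with error $\varepsilon$.*

(a) *For every $a$, $\ d(P,a)\le C\big(\varepsilon+\sup_\gamma|F(\gamma)-\Lambda_\gamma\cdot a|\big)$.*

(b) *If $h$ can tend to $0$ with either sign, then $|F(\gamma)-\Lambda_\gamma\cdot a|\le\varepsilon+Cd(P,a)$.*

(c) *Suppose that $h_k\to0$ and $(P-P_k)/h_k\to\zeta$. Suppose also that each $\gamma$ is a limit of characteristics of $u^{h_k}$ ending at $P_k$. Then there is $c$, independent of the predictions, with $d(P,(c,\zeta))\le C\varepsilon$.*

*Proof.* (a) Choose $h_k\to0$ and $Q_k\to P$ such that
$$E_k=U^{h_k}(Q_k)-U(Q_k+h_k\zeta)-h_kc$$
satisfies $|E_k|/|h_k|\to d(P,a)$. The first type of test sequence has $Z_k=E_k$ at $Q_k+h_k\zeta$. The second has $Z_k=-E_k$ at $Q_k$. By Lemma 4 we can apply (10), along a subsequence, to both types and all families. This bounds $\pm l_i(0)\cdot E_k$ for every $i$. Finally absorb the term $CC_0\delta\,d(P,a)$.

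(b) Use (9) and (10) with $U_k=U$, $\gamma_k=\gamma$, and both signs of $h$.

(c) Along a subsequence, $(U^{h_k}(P_k)-U(P))/h_k$ converges to some $c$. Let $a=(c,\zeta)$. The first type of test sequence has $Z_k(P,a)=o(h_k)$, and the second has $Z_k(P_k,a)=o(h_k)$. Apply (10) along $\gamma$ for the first type and along the approximating characteristics for the second. The two types have increments of opposite sign, so
$$|F(\gamma)-\Lambda_\gamma\cdot a|\le\varepsilon+C_0\delta\,d(P,a).$$
Insert this in (a) and absorb. ∎

If $\|U^h-U\|_\infty=o(h)$, then $d(P,a)=|a|_P$, and $F=0$ is a prediction with error $0$ by Lemma 6(a). Taking $U^h=U$ in Lemma 7(a), we find
$$|a|_P\le C\sup_{\gamma\in\Gamma(P)}|\Lambda_\gamma\cdot a|.\tag{12}$$
So the common kernel of the forms $\Lambda_\gamma$, $\gamma\in\Gamma(P)$, is exactly $N_P$. They span a space of dimension $n+2-\dim N_P$, and they are linearly independent precisely when $P$ is simple.

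**Lemma 8.** *For $\gamma\in\Gamma(P)$ there is a measure $\mu\ll|d\Lambda|$ on $(0,t_P)$, of mass at most $C\delta$, such that*
$$|b\cdot d\Lambda|\le|b(s)|_{(s,\gamma(s))}\,d\mu\qquad\text{for every Borel field }b.$$
*In particular, $\mu$ has no atoms at continuity points of $u$.*

*Proof.* Abbreviate $|\cdot|_s=|\cdot|_{(s,\gamma(s))}$. Lemma 3 with $V=U$, together with (9), gives
$$\Big|\int b\cdot d\Lambda\Big|\le C\delta\sup_s|b(s)|_s\qquad\text{for }b\in C_c^\infty(0,t_P).$$
Write $d\Lambda=\ell\,|d\Lambda|$. Define $\mu=q\,|d\Lambda|$, where
$$q(s)=\sup\{\ell(s)\cdot b:\ b\in\mathbb Q^{n+2},\ |b|_s<1\}.$$
The mass of $\mu$ is the supremum of finite sums $\sum_j\int_{K_j}b_j\cdot d\Lambda$, where the $K_j$ are disjoint compact sets and $|b_j|_s<1$ on $K_j$. This condition is open in $s$. So each such sum is a limit of integrals of smooth fields $\sum\chi_jb_j$ with $|\cdot|_s\le1$, and is at most $C\delta$. The stated inequality follows from the definition of $q$. ∎

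## 5. Proof of Theorem B

### Uniqueness

Let $a$ be the difference of two linearized solutions with the same initial motions. It is defined on the intersection of their domains, which is thick. Put $m=\sup|a_P|_P$. By (1), (12) and Lemma 8, $m\le C\delta m$. Hence $m=0$, which proves (a).

### Derivatives solve the linearized problem

Suppose that $d=0$ on a thick set. Where $d(P)=0$, let $a_P$ be the motion of least Euclidean norm with $d(P,a_P)=0$. This field is Borel, since $d(P,a)$ is Borel in $P$ and continuous in $a$. By (8), $|a_P|_P\le M$.

Let $d(P)=0$ and $\gamma\in\Gamma(P)$. Take the path $b$ from the proof of Lemma 6(c), with $m=0$. By Lemma 8, we can choose the exceptional intervals with total $\mu$-measure at most $\eta$. By (8), $|b(s)-a_{(s,\gamma(s))}|_s\le e(s)$. So the number $F$ in (11) differs from the right side of (1) by at most $CM\eta$. By Lemma 7(b), it differs from the left side by at most $CM\eta$. Letting $\eta\to0$ proves (1).

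It remains to show that the defect vanishes.

### Part (b)

Let $m=\sup_{t\le T}d$. At any point $P$ with $0<t_P\le T$, Lemma 6(c) gives predictions $F(\gamma)$ with error $C(\delta m+M\eta)$. Since $P$ is simple, some motion $a$ satisfies $\Lambda_\gamma\cdot a=F(\gamma)$ for all $\gamma\in\Gamma(P)$. Lemma 7(a), with $\eta\to0$, gives $m\le C\delta m$. Hence $m=0$.

### Part (c)

At a point that is not simple, the equations $\Lambda_\gamma\cdot a=F(\gamma)$ are overdetermined. We show that for almost every parameter the local configuration persists, so that Lemma 7(c) applies instead.

Let $\mathcal T$ consist of $T$ and the positive rationals. Let $S$ be the union of the lines $t\in\mathcal T$ and the set of discontinuity points with $t>0$. We first show that $S$ controls the other points.

**Lemma 9.** *Let $h$ range over a punctured neighbourhood of $0$, and let $m=\sup_Sd$. Let $\Sigma$ be a characteristic or a horizontal line. Then $d\le Cm$ on $\Sigma$, except at countably many continuity points.*

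*Proof.* Fix $\eta\le\delta$. Countably many $\eta$-quiet triangles cover the continuity points with $t>0$. Fix one of them, $\Delta$, and a time $t_0\in\mathcal T$ above its base.

For each point $Q$ at time $t_0$, choose $b_Q$ with $d(Q,b_Q)\le m$. By Lemma 6(b), a characteristic in $\Delta$ starting at $Q$ has the prediction $F(\gamma)=\Lambda(t_0+)\cdot b_Q$, with error $\varepsilon=C(m+M\eta)$. This number depends only on an initial piece of $\gamma$. With $\varepsilon'=2\varepsilon+Cm$ we have:

$(*)$ If two such $j$-characteristics meet at a point of $\Delta$ after time $t_0$, and some $j$-characteristic continues forward from that point, then their predictions differ by at most $\varepsilon'$.

Indeed, continue both curves along that characteristic to a point $X\in\Delta$ with $t_X\in\mathcal T$. The two extended curves have the same form $\Lambda_\gamma$. Now use Lemma 7(b) with a motion of defect at most $m$ at $X$.

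We claim that only countably many $P\in\Sigma\cap\Delta$ with $t_P>t_0$ are the endpoint of two such characteristics $\gamma_P^\pm$, of the same family $j$, with $F(\gamma_P^+)-F(\gamma_P^-)>\varepsilon'$.

For each such $P$, choose a rational $\alpha$ with $F(\gamma_P^-)<\alpha<F(\gamma_P^+)-\varepsilon'$. Choose also a rational point $(s,y)$, with $t_0<s<t_P$, strictly between the two curves. If there are uncountably many $P$, then two distinct points $P,P'$, with $t_P\le t_{P'}$, share $j,\alpha,s,y$ and the order of the two curves at time $s$. There are two cases.

- If $\Sigma$ is a $j$-characteristic, it continues beyond $P$. This contradicts $(*)$ at $P$.
- Otherwise, at time $t_P$ both curves $\gamma_{P'}^\pm$ lie strictly on the same side of $P$. This is clear if $\Sigma$ is horizontal, and follows from strict hyperbolicity if $\Sigma$ belongs to another family. Say they lie on the right. Then the curve of $P'$ that passes left of $(s,y)$ meets the curve of $P$ that passes right of it, at a time in $(s,t_P)$. These two curves have opposite superscripts, which again contradicts $(*)$.

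This proves the claim.

At a continuity point, $\Lambda_\gamma\cdot(c,0)=l_j(u(P))\cdot c$ for every $j$-characteristic ending there. Choose $c$ to match one prediction from each family. Outside the countable set in the claim, Lemma 7(a) gives $d(P)\le C(m+M\eta)$. Take the union of the exceptional sets over all $\Delta$, all $t_0$, and a sequence $\eta\to0$. ∎

**Lemma 10.** *Let $E\subset\mathbb R$ carry a separable metric, and let $\sigma:E\to\mathbb R$. Suppose that for every $\theta\in E$,*
$$|\theta'-\theta|=o(|\sigma(\theta')-\sigma(\theta)|)\quad\text{as }\theta'\to\theta\text{ in this metric}.$$
*Then $E$ is Lebesgue null.*

*Proof.* This is a classical Denjoy–Saks type argument. For each $\varepsilon>0$, the set $E$ is a countable union of sets on which $|\theta'-\theta|\le\varepsilon|\sigma(\theta')-\sigma(\theta)|$. Indeed, take the points $\theta$ for which this holds for all $\theta'$ within distance $1/k$, and split them into countably many sets of diameter less than $1/k$.

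Let $E'$ be one of the sets for $\varepsilon=1$. On $E'$ we have $\theta=\phi(\sigma(\theta))$ for a Lipschitz function $\phi:\mathbb R\to\mathbb R$. Intersect $E'$ with the sets for smaller $\varepsilon$, and discard the countably many isolated points of their images under $\sigma$. This shows that $\phi'=0$ a.e. on $\sigma(E')$. So $E'=\phi(\sigma(E'))$ is null. ∎

Now consider the family $U^\theta$. After rescaling time, $\Gamma^\theta(P)$ is a nonempty compact subset of $C[0,1]$, by Lemma 4. Such sets form a separable space in the Hausdorff metric.

Call $P\in S^\theta$ *persistent* if there are $\theta_k\to\theta$, $\theta_k\ne\theta$, and points $P_k$ with
$$|P_k-P|=O(|\theta_k-\theta|),\qquad\Gamma^{\theta_k}(P_k)\to\Gamma^\theta(P).$$
If $t_P\in\mathcal T$, we also require $t_{P_k}=t_P$.

**Lemma 11.** *For almost every $\theta$, all points of $S^\theta$ are persistent.*

*Proof.* For each exceptional $\theta$, choose a non-persistent point $P(\theta)=(t(\theta),x(\theta))$. Split the exceptional parameters into countably many sets $E$: one for each value of $t(\theta)$ in $\mathcal T$, and one for the rest. Give each $E$ the separable metric induced by
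$$\theta\mapsto\big(\theta,\ P(\theta),\ \Gamma^\theta(P(\theta))\big).$$
Let $\theta_k\to\theta$ in this metric, with $\theta_k\neq\theta$, and write $P_k=P(\theta_k)$ and $P=P(\theta)$. Non-persistence gives
$$|\theta_k-\theta|=o(|P_k-P|).$$
If $t(\cdot)$ is a constant in $\mathcal T$, Lemma 10 applies with $\sigma=x(\cdot)$.

On the remaining set, $P$ is a discontinuity point. We claim that $|P_k-P|=O(|t(\theta_k)-t(\theta)|)$. If not, put $h_k=|P_k-P|$. Along a subsequence, $(P-P_k)/h_k\to(0,\pm1)$.

Regard $U^{\theta_k}$ as a family indexed by $h_k$. By Theorem A it differs from $U^\theta$ by $o(h_k)$. So $d(P,a)=|a|_P$, and there are predictions with error $0$. Lemma 7(c) gives $|(c,0,\pm1)|_P=0$ for some $c$. This says that $u^\theta$ has the essential limit $\mp c$ at $P$, a contradiction.

Hence Lemma 10 applies with $\sigma=t(\cdot)$. ∎

To finish the proof of (c), fix $\theta$ as in Lemma 11, with shift differentiable data. Let $m=\sup_{S^\theta}d\le M$. By Lemmas 9 and 6(c), all characteristics ending at a point $P\in S^\theta$ have predictions with error $C(\delta m+M\eta)$.

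By persistence, Lemma 7(c) applies along a subsequence of $h_k=\theta_k-\theta$. Letting $\eta\to0$, we obtain a motion with $d(P,a)\le C\delta m$, and with $\tau=0$ if $t_P\in\mathcal T$. Hence $m\le C\delta m$, so $m=0$. By Lemma 9, $d=0$ on a thick set. This completes the proof of Theorem B. ∎

## 6. The cost functional and the adjoint

Constants $C_\Phi$ may also depend on $\Phi$.

**Proof of Corollary C.** For two small BV profiles $v,\tilde v$ with primitives $V,\tilde V$, write $\Phi(x,v)-\Phi(x,\tilde v)=\bar g\cdot(v-\tilde v)$. The averaged gradient $\bar g$ has compact support and variation at most $C_\Phi$. Integration by parts gives
$$\Big|\int\Phi(x,v)-\Phi(x,\tilde v)\,dx\Big|\le C_\Phi\sup_{|x|\le L}|V-\tilde V|.\tag{13}$$

Let $b(x)=(c(x),0,\xi(x))$ be smooth, and take $\tilde V(x)=U(T,x+h\xi(x))+hc(x)$. Then
$$\tilde v=(1+h\xi')\,u(T,x+h\xi)+hc'.$$
A Taylor expansion and the substitution $x\mapsto x+h\xi(x)$ give
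$$\int\Phi(x,\tilde v)\,dx=J(u_0)+h\int\big(g\cdot c'+\xi'(g\cdot u-\Phi)-\xi\Phi_x\big)dx+o(h).$$
By the BV chain rule, $D^c(g\cdot u-\Phi)=u\cdot D^cg-\Phi_x\,dx$. So an integration by parts shows that the last integral equals $\mathcal J(b)$. With (13) we obtain
$$\limsup_{h\to0}\Big|\frac{J(u_0^h)-J(u_0)}h-\mathcal J(b)\Big|\le C_\Phi\sup_{|x|\le L}d((T,x),b(x)).\tag{14}$$

Each jump term in $\mathcal J$ equals $\xi([\Phi]-g^+\cdot[u])-[g]\cdot w^-$, and $\xi[u]=[w]$. Hence
$$|\mathcal J(a)|\le C_\Phi\sup_{|x|\le L}|a(x)|_{(T,x)}.$$

Suppose now that the family is shift differentiable on $t=T$, with motions $a(x)$ having $\tau=0$. As in Lemma 6(c), a partition of unity gives a smooth $b$ with defect at most $3\eta$ on $[-L,L]$. By (8), $|\mathcal J(b)-\mathcal J(a)|\le C_\Phi\eta$. So (14) gives $dJ/dh=\mathcal J(a)$. This covers case (c).

In case (b), the assumption $\#\Gamma(P)\le n+1$ gives $N_P\ne\{0\}$. Then $N_P$ contains a motion with $\tau\ne0$. Indeed, a nonzero element with $\tau=0$ forces $P$ to be a continuity point, and there $(f(u(P)),1,0)\in N_P$. So we can again take $\tau=0$ on $t=T$.

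For the data $u_0+hv$, the derivative is linear in $v$ by Theorem B(a). By (13) and Theorem A, the difference quotients of $J$ are uniformly Lipschitz in $v$ for the seminorm $\sup_{|x|\le L+T}|\int_{-\infty}^xv|$. The unit ball of $L^1\cap BV$ is totally bounded for this seminorm. So the quotients converge uniformly on that ball, which is Fréchet differentiability. ∎

**Proof of Theorem D.** Let $\Omega=\{0\le t\le T,\ |x|\le L+T-t\}$, with base $B$. Let $\mathcal G$ be the compact set of pairs $(P,\omega)$ such that $P\in\Omega$ and $\omega$ is an essential cluster value of $u$ at $P$.

*Step 1: a residual estimate.* Consider smooth fields of motions $a(t,x,y)$, where $y\in\mathbb R^n$. We require them to be independent of $y$ near $t=0$ and $t=T$, and to obey the restrictions stated after (2). Put $a_P=a(P,U(P))$ and
$$D_t=\partial_t-f(\omega)\cdot\nabla_y,\qquad D_x=\partial_x+\omega\cdot\nabla_y,\qquad\mathcal La=(D_ta)\langle\omega\rangle+A(\omega)(D_xa)\langle\omega\rangle .$$
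Evaluated at $y=U(P)$, the residual $\mathcal La$ is a continuous function on $\mathcal G$. On $C(B;\mathbb R^n)\times C(\mathcal G;\mathbb R^n)$ define the seminorm
$$\|(\phi_0,\phi)\|=\max|\phi_0|+\int_0^T\max|\phi(t,\cdot,\cdot)|\,dt .$$

Take the family $u_0+hv$, and put $w_v(x)=\int_{-\infty}^xv$. Along an $i$-characteristic, $b(s)=a_{(s,\gamma(s))}$ is a path, and $\Lambda\cdot\dot b=l_i(\omega)\cdot\mathcal La$. Let $m=\sup_\Omega d(P,a_P)$. Lemmas 6(a) and 7(a) give
$$m\le C\,\|(c(0,\cdot)-w_v,\ \mathcal La)\|+C\delta m .$$
Absorb the last term, and use (14) and the hypothesis. For all $v\in K$ and all $a$,
$$R(v)+\mathcal J(a(T,\cdot))+C_\Phi\|(c(0,\cdot)-w_v,\ \mathcal La)\|\ge0 .$$

*Step 2: separation.* We use the Mazur–Orlicz form of the Hahn–Banach theorem [15, §1]. It states: if $k$ is convex, $j$ is affine, $N$ is a seminorm and $k+N\circ j\ge0$ on a convex set, then $k+\ell\circ j\ge0$ on that set for some linear $\ell\le N$.

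By the Riesz theorem, $\ell$ is here a pair of vector measures $\psi_0$ on $B$ and $\psi$ on $\mathcal G$. The time marginal of $|\psi|$ is at most $C_\Phi\,dt$. Since $a$ ranges over a vector space, we obtain
$$\mathcal J(a(T,\cdot))+\int c(0,\cdot)\cdot d\psi_0+\int\mathcal La\cdot d\psi=0,\qquad R(v)\ge\int w_v\cdot d\psi_0 .\tag{15}$$

*Step 3: $\psi$ has no mass on discontinuities.* Testing (15) with $c$ alone gives
$$\int\big(D_t\varphi+D_x\varphi\,A(\omega)^\top\big)\,d\psi=0$$
for every scalar $\varphi(t,x,y)\in C^1$ that vanishes near $t=0$ and $t=T$. Take $\varphi=\chi\,\varepsilon\arctan(\phi/\varepsilon)$, with $\phi\in C^1$ and a cutoff $\chi(t,x)$, and let $\varepsilon\to0$. It follows that the projection of $(D_t\phi+D_x\phi\,A^\top)\psi$ to $\Omega$ vanishes on the set where $\phi(P,U(P))=0$.

Let $\beta$ be a shock curve from (F3). Over its shock points, $\psi$ consists of two measures $\psi^\pm(t)\,dt$, carried by $\omega=u^\pm$. Put $z^\pm=(A(u^\pm)^\top-\dot\beta)\psi^\pm$.

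By Lusin approximation, $\beta(t)$ and $U(t,\beta(t))$ agree with $C^1$ functions, together with their derivatives, outside a set of times of arbitrarily small measure. We may therefore use $\phi=x-\beta(t)$ and the components of $\phi=y-U(t,\beta(t))$. With (5), they give
$$z^++z^-=0,\qquad z^+\otimes u^++z^-\otimes u^-=0\qquad\text{for a.e. }t .$$
Since $u^+\ne u^-$, we get $z^\pm=0$. By the strict Lax inequalities, $\dot\beta$ is not an eigenvalue of $A(u^\pm)$, so $\psi^\pm=0$. The countably many remaining discontinuity points, and the line $t=0$, have no mass by the bound on the time marginal.

*Step 4: the adjoint state.* We can now regard $\psi$ as a measure $\psi_t\,dt$ on $\Omega$, carried by the continuity points of $u$, with $|\psi_t|(\mathbb R)\le C_\Phi$. By (15),
$$\partial_t\psi+\partial_x(A(u)^\top\psi)=0,$$
with initial value $\psi_0$ and final value $g_x$. In particular $\psi_t(\mathbb R)=0$.

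Put $p(t,x)=\psi_t((-\infty,x])$. Then $p$ has compact support, $\mathrm{TV}p(t)\le C_\Phi$, and $p_t=-A(u)^\top p_x$. So $p$ is Lipschitz in time with values in $L^1$.

Integrate the two terms involving $\psi_0=p_x(0,\cdot)$ by parts. The identity in (15) becomes (2), and the inequality becomes $\int p(0,x)\cdot v(x)\,dx+R(v)\ge0$. ∎

## References

1. S. Bianchini, On the shift differentiability of the flow generated by a hyperbolic system of conservation laws, *Discrete Contin. Dynam. Systems* 6 (2000), 329–350.
2. F. Bouchut, F. James, Differentiability with respect to initial data for a scalar conservation law, in *Hyperbolic Problems: Theory, Numerics, Applications*, Birkhäuser, 1999.
3. J. Breitkopf, S. Ulbrich, A sensitivity calculus for optimal control of the generalized Riemann problem for hyperbolic systems of conservation laws, arXiv:2509.22076.
4. A. Bressan, *Hyperbolic Systems of Conservation Laws: The One-Dimensional Cauchy Problem*, Oxford University Press, 2000.
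5. A. Bressan, R. M. Colombo, Decay of positive waves in nonlinear systems of conservation laws, *Ann. Scuola Norm. Sup. Pisa* 26 (1998), 133–160.
6. A. Bressan, G. Guerra, Shift-differentiability of the flow generated by a conservation law, *Discrete Contin. Dynam. Systems* 3 (1997), 35–58.
7. A. Bressan, P. G. LeFloch, Structural stability and regularity of entropy solutions to hyperbolic systems of conservation laws, *Indiana Univ. Math. J.* 48 (1999), 43–84.
8. A. Bressan, T.-P. Liu, T. Yang, $L^1$ stability estimates for $n\times n$ conservation laws, *Arch. Ration. Mech. Anal.* 149 (1999), 1–22.
9. A. Bressan, A. Marson, A variational calculus for discontinuous solutions of systems of conservation laws, *Comm. Partial Differential Equations* 20 (1995), 1491–1552.
10. A. Bressan, A. Marson, A maximum principle for optimally controlled systems of conservation laws, *Rend. Sem. Mat. Univ. Padova* 94 (1995), 79–94.
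11. A. Bressan, W. Shen, Optimality conditions for solutions to hyperbolic balance laws, *Contemp. Math.* 426 (2007), 129–152.
12. G. Crasta, P. G. LeFloch, Existence result for a class of nonconservative and nonstrictly hyperbolic systems, *Commun. Pure Appl. Anal.* 1 (2002), 513–530.
13. C. M. Dafermos, Generalized characteristics in hyperbolic systems of conservation laws, *Arch. Ration. Mech. Anal.* 107 (1989), 127–155.
14. P. G. LeFloch, Stability in the $L^1$ norm via a linearization method for nonlinear hyperbolic systems, arXiv:0812.3999.
15. S. Simons, *From Hahn–Banach to Monotonicity*, 2nd ed., Lecture Notes in Math. 1693, Springer, 2008.
16. S. Ulbrich, A sensitivity and adjoint calculus for discontinuous solutions of hyperbolic conservation laws with source terms, *SIAM J. Control Optim.* 41 (2002), 740–797.
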